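# Asymptotics of the hard edge Pearcey gap probability for every β

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the β-Laguerre process at the time when its lowest particle reaches the hard edge. For every β > 0 we prove that the local limit exists and find the complete large gap expansion, including the constant term. For β = 2 this evaluates the constant left open by Yao and Zhang and corrects their logarithmic term. For β = 1 it gives the sharp upper tail of the least singular value of a critically shifted real Ginibre matrix. The proof uses quadratic and cubic loop equations for a log-gas with two species.

## 1. Introduction and statement of the results

Dyson's description of eigenvalues as repelling diffusions makes sense at every inverse temperature β > 0. Its half-line version is the β-Laguerre process, which for β = 2 consists of non-intersecting squared Bessel paths [KO]. If all particles start from one positive point, the lowest reaches the origin at a critical time, when the density diverges like $x^{-1/3}$.

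Fix $\beta>0$ and $\alpha>-1$, and put
$$\theta=\beta/2,\qquad \epsilon=\theta-1,\qquad b=\theta\alpha,\qquad a=b+\epsilon,\qquad \nu=\theta n .$$
For $n$ particles started at $\tau/p^2$, the positions at time $1/(2p)$ have density proportional to
$$\prod_{i=1}^n x_i^ae^{-px_i}\,|\Delta(x)|^{\beta}\,{}_0F_1^{(2/\beta)}(\nu+b;\tau x),\qquad x_i>0, \tag{1.1}$$
where ${}_0F_1$ is the hypergeometric function built from Jack polynomials [Fo, Ch. 13]. For β = 1, 2, 4 and integer α this is the $n\times(n+\alpha)$ Wishart ensemble with a scalar source. The critical regime is
$$n\to\infty,\qquad \nu p^2\to1,\qquad \tau-\nu p\to\rho\in\mathbb R. \tag{1.2}$$

For β = 2, the correlation kernel converges in this regime to the hard edge Pearcey kernel $K_\alpha(x,y;\rho)$ [KMW, Theorem 1.1]; see also [DF, DV]. Large gaps of the thinned process were treated in [DXZ2]. Yao and Zhang [YZ] analysed $\det(I-K_\alpha|_{(0,s)})$ through a $3\times3$ Riemann–Hilbert problem, but could not evaluate the constant term. The same constant problem was left open for the Pearcey determinant [DXZ1].

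For general β, the constants at the regular soft edge, hard edge and bulk were obtained recently [Du, LG]; the first had been predicted in [BEMN]. At Pearcey points, the results we know for β ≠ 2 concern characteristic polynomials [FoL] and, for real matrices, lower tail estimates [CES]. We know of no earlier large gap result there, even at leading order.

**Theorem 1.1.** *Under (1.2), the points of (1.1) converge in law to a point process on $(0,\infty)$ that depends only on $\beta,\alpha,\rho$. The probability of no point in $(0,s]$ converges to a positive limit $e^{F(s;\rho)}$, which is continuous in β.*

Our main result involves the Barnes double zeta function, through
$$\mathcal G(x)=\frac{\partial}{\partial t}\Big|_{t=0}\sum_{i\ge1,\ j\ge0}(x+i+\theta j)^{-t},$$
where the sum is continued analytically in $t$.

**Theorem 1.2.** *There are functions $c_j(\rho)$ such that for every $J\ge0$, as $s\to\infty$,*
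$$\begin{aligned}F(s;\rho)={}&\frac1\theta\Big[-\frac{9}{2^{14/3}}s^{4/3}+\frac\rho2s+\frac{3b+6\epsilon-\rho^2}{2^{7/3}}s^{2/3}-\frac{(b+(\sqrt6-1)\epsilon)\rho}{2^{2/3}}s^{1/3}+\frac{\rho^4}{108}+\frac{(2b+\epsilon)\rho^2}{12}\Big]\\&+\frac{\theta+\theta^{-1}-3}{18}\ln s+C+\sum_{j=1}^Jc_j(\rho)s^{-j/3}+O(s^{-(J+1)/3}),\end{aligned}\tag{1.3}$$
*locally uniformly in ρ, where*
$$C=\mathcal G(0)+\frac{\theta+\theta^{-1}-3}{36}\ln\frac{27}{128}-\frac1\theta\Big[\frac{b^2}2\ln2+\frac{\epsilon^2}2\ln72+\epsilon(b-\epsilon)\ln(\sqrt2+\sqrt3)\Big].\tag{1.4}$$

We comment on two cases. For β = 2, the estimates behind the kernel convergence in [KMW] are locally uniform in $x,y>0$. Hence $F=\ln\det(I-K_\alpha|_{(0,s)})$, and
$$C=\zeta'(-1)+\Big(\frac7{36}-\frac{\alpha^2}2\Big)\ln2-\frac1{12}\ln3 .$$
The other terms agree with [YZ, Theorem 1.1], with one exception. The coefficient of $\ln s$ is $-1/18$ for all α, whereas the arXiv version of [YZ] has $-(12\alpha^2+1)/72$. The two coincide at $\alpha=\pm\frac12$. They coincide for all α if the sign of the term containing $4\alpha^2-1$ in [YZ, Section 5] is reversed.

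For β = 1, let $X_n$ be an $n\times n$ matrix with independent real $N(0,1/n)$ entries. Then
$$\lim_{n\to\infty}\ln\mathbb P\big((n/2)^{3/2}\sigma_{\min}(X_n-I)^2>s\big)=-\frac{9s^{4/3}}{2^{11/3}}-\frac{3s^{2/3}}{2^{4/3}}-\frac{\ln s}{36}+C+o(1),$$
where $C=\frac12\zeta'(-1)-\frac49\ln2-\frac{13}{24}\ln3+\frac12\ln(\sqrt2+\sqrt3)$.

In Section 2 we realize (1.1) as a marginal of a gas with inverse temperatures β and 4/β. Its two loop equations can be studied entirely inside the gap. Section 3 introduces the spectral curve, Section 4 contains the asymptotic analysis, and Section 5 proves the theorems.

Several ideas come from elsewhere. Cubic loop equations and the Miura transformation belong to the theory of $W_3$ symmetry [FL, CRZ], and for β = 2 our gas is an Angelesco ensemble [DK]. Moment bounds by integration by parts are used in [LLW, BMP], and the Bergman kernel describes covariances in [EO]. Duan [Du] evaluates a loop equation where its linear coefficient vanishes. He fixes the constant by a Laguerre integral, in the manner of [DIK]. Our uniqueness argument is in the spirit of [AH].

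**Notations.** We write Δ for the Vandermonde determinant, $\|\cdot\|_l$ for the $L^l$ norm of a random variable, and $|\cdot|_{\mathbb D}$ for the supremum over a disc $\mathbb D$. We set $b_+=b+2\epsilon$ and $b_-=b-\epsilon$. Constants in $O$ and $\lesssim$ are locally uniform in β, α, ρ.

## 2. Preliminaries

### 2.1 A gas with two species

For $p,q>0$ and $s\ge0$, let $\mathbb P_s$ be the law on $y_m<\dots<y_1<0\le s<x_1<\dots<x_n$ with density $\varrho/Z(s)$, where
$$\varrho=\prod_ix_i^ae^{-px_i}\prod_j|y_j|^\alpha e^{qy_j/\theta}\,|\Delta(x)|^{2\theta}|\Delta(y)|^{2/\theta}\prod_{i,j}(x_i-y_j).$$
Put $\mathcal E(s)=Z(s)/Z(0)=\mathbb P_0(x_1>s)$.

The Laguerre case of Kaneko's integral ([Ka], [Fo, Ch. 13]) states that $\int\varrho\,dy$ is proportional to (1.1) with ${}_0F_1$ replaced by ${}_1F_1^{(2/\beta)}(-m;\nu+b;-qx)$. The Laguerre mean of a Jack polynomial $C_\lambda(x)$ is $p^{-|\lambda|}[\nu+b]_\lambda C_\lambda(1^n)$. Termwise integration and the binomial theorem therefore give
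$$Z(0)=(1+q/p)^{nm}\int\prod x_i^ae^{-px_i}|\Delta(x)|^{2\theta}dx\int\prod|y_j|^{\alpha+n}e^{qy_j/\theta}|\Delta(y)|^{2/\theta}dy.\tag{2.1}$$
As $s\to\infty$ the species decouple, and the Laguerre–Selberg integral yields
$$\mathcal E(s)\sim e^{-nps}(ps)^{n(m+a)}(1+p/q)^{-nm}\prod_{i=0}^{n-1}\frac{\Gamma(1+\theta i)}{\Gamma(1+m+a+\theta i)}.\tag{2.2}$$

Call a sequence of gases *critical* if $\theta$ converges to a positive limit and
$$p,q\to0,\qquad qm-p\nu\to\rho,\qquad p\nu(p+q)\to1 .$$
If $q=\tau/m$ and $m\to\infty$ with $n$ fixed, the $x$-marginal of $\mathbb P_0$ converges to (1.1) in total variation, by Scheffé's lemma. Choosing $m=m(n)$ large enough, it suffices to prove both theorems for critical sequences.

### 2.2 The loop equations

From now on $s>0$. Let $\mu_1=\theta\sum\delta_{x_i}$, $\mu_2=\sum\delta_{y_j}$, $u=-(2p+q)/3$ and $v=(p+2q)/3$. Define
$$U(z)=u+\int\frac{d\mu_1(x)}{z-x},\qquad V(z)=v+\int\frac{d\mu_2(y)}{z-y},$$
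$$t_1=U(U+V+a/z)+\epsilon U',\qquad t_3=V(V+b/z)-\epsilon V',\qquad t_2=t_3+UV .$$
With $Df=(zf)'/z$, put
$$T=t_1+t_3,\qquad W=Vt_1+\epsilon Dt_3=Ut_2+\epsilon Dt_2 .$$
The two expressions for $W$ agree because $a-b=\epsilon$. The parts of top degree in $T$ and $W$ are
$$\mathsf Q=U^2+UV+V^2,\qquad \mathsf C=UV(U+V).$$
Write $T=\sum T_jz^{-j}$ and $W=\sum W_jz^{-j}$ at infinity. The first two coefficients are deterministic:
$$T_0=u^2+uv+v^2,\quad T_1=qm-p\nu+au+bv,\quad W_0=uv(u+v),\quad W_1=qum-pv\nu+auv+\epsilon v^2 .$$
Along a critical sequence, $(T_0,T_1,W_0,W_1)\to(0,\rho,0,-1)$. With $\Pi=z(z-s)$, let
$$\mathsf A=\Pi\,(T-T_0-T_1/z),\qquad \mathsf B=\Pi\,(W-W_0-W_1/z).\tag{2.3}$$

For a vector field with components $\varphi(x_i)$ and $\psi(y_j)$, where φ may depend on $y$ and ψ on $x$, set
$$\delta(\varphi,\psi)=\theta\varrho^{-1}\Big(\sum_i\partial_{x_i}(\varphi(x_i)\varrho)+\sum_j\partial_{y_j}(\psi(y_j)\varrho)\Big).$$
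Let $\nabla\Phi$ be the derivative of Φ along the field, and let $|\nabla|\Phi$ be the same sum with absolute values. If $\varphi(s)=\psi(0)=0$, integration by parts has no boundary terms. For the smooth functions of polynomial growth used below, we obtain
$$\mathbb E_s[\delta\,\Phi]=-\theta\,\mathbb E_s[\nabla\Phi],\qquad \|\delta\|_{2l}^2\lesssim\big\||\nabla|\delta\big\|_l .\tag{2.4}$$
The inequality follows by taking $\Phi=\delta^{l-1}\bar\delta^{\,l}$ and applying Hölder's inequality.

The polar part of $t_1$ at $x_i$ is $\theta\varrho^{-1}\partial_{x_i}(\varrho/(z-x_i))$, and that of $t_2$ at $y_j$ is $\theta\varrho^{-1}\partial_{y_j}(\varrho/(z-y_j))$. Also $T$ and $W$ have at most simple poles at $0$, and $\Pi Dt_2=(\Pi t_2)'-zt_2$. Comparing polar parts gives the loop equations
$$\mathsf A(z)=T_2+\delta(\varphi_z,\varphi_z),\qquad \mathsf B(z)=W_2+\delta(V\varphi_z,\ U\varphi_z+\epsilon\psi_z),\tag{2.5}$$
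where $\varphi_z(x)=\Pi(x)/(z-x)$ and $\psi_z(y)=\partial_z\varphi_z(y)-y/(z-y)$. These fields vanish at the walls. In particular, $\mathbb E_s\mathsf A$ and $\mathbb E_s\mathsf B$ do not depend on $z$.

**Lemma 2.1.** *We have*
$$\theta s\,\partial_s\ln\mathcal E=\mathbb E_s\mathsf A,\qquad \theta q(p+q)\,\partial_q\ln\mathcal E=\mathbb E_s[v\mathsf A-\mathsf B].$$

*Proof.* Expansion at infinity gives, with $N_0=\nu^2+\nu m+m^2+b\nu+am$,
$$T_2=-p\theta\sum x_i+q\sum y_j+N_0,\qquad vT_2-W_2=(p+q)\Big(q\sum y_j+m(m+a)\Big)+p\nu m.\tag{2.6}$$
The first identity follows from $Z(s;p,q)=s^{N_0/\theta}Z(1;ps,qs)$. For the second, $\theta\partial_q\ln Z(s)=\mathbb E_s\sum y_j$, while (2.1) gives $\theta q(p+q)\partial_q\ln Z(0)=-(p+q)m(m+a)-p\nu m$. ∎

## 3. Meromorphic r-functions on a Riemann surface

In Sections 3 and 4 we multiply all lengths by $2/s$ and use the variable $\xi=z-1$. The gap becomes $(-1,1)$, and $\Pi=\xi^2-1$. This leaves $\mathsf A$ unchanged and multiplies $\mathsf B$ by $s/2$. We consider two cases, each with a large parameter $k$.

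**(I)** Here θ is rational, $p=q$ and $m=\nu+\epsilon$. The scale-invariant quantity $\sigma=ps/\nu$ determines $h\in(0,1)$ through $\sigma=8h^{3/2}/(1-h^2)$. Put
$$k=\frac{2\nu h}{1+h},\qquad d=\kappa=0,\qquad \gamma=2\nu p^2 .$$
In the new units, $p=2k\sqrt h/(1-h)$.

**(II)** Here $n\to\infty$ along a critical sequence with $s$ fixed. Put
$$k=(s/4)^{2/3},\qquad d=\rho\sqrt k/3,\qquad h=p=0,\qquad \kappa=6kd,\qquad \gamma=4k^3 .$$
Errors that vanish as $n\to\infty$ are not displayed in this case.

In both cases $(T_0,T_1,W_0,W_1)=(p^2,\kappa,0,-\gamma-ap^2)$. At leading order, (2.3) suggests the system
$$\Pi\mathsf Q=p^2\Pi+\kappa(\xi-1)+A,\qquad \Pi\mathsf C=B-\gamma\xi,\tag{3.1}$$
with unknown constants $A,B$.

Let $\mathcal N$ be the class of pairs $(U,V)$ of the form in Section 2.2, with $u\le0\le v$ and positive measures on $[1,\infty)$ and $(-\infty,-1]$. On compact subsets of their domains, $U$, $V$ and their derivatives are $O(V(0)-U(0))$. Subsets of $\mathcal N$ defined by a bound on $V(0)-U(0)$ are compact for locally uniform convergence.

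**Lemma 3.1.** *Let $\kappa=0$. If $p=\gamma=0$, the only solution of (3.1) in $\mathcal N$ is zero. If $\gamma>0$, there is at most one solution.*

*Proof.* Both $U$ and $V$ solve $r^3-\mathsf Qr+\mathsf C=0$. If $p=\gamma=0$, this reads $\Pi r^3-Ar+B=0$ on their whole domains. Letting $\xi\to+\infty$ for $V$ gives $B\le0$, and letting $\xi\to-\infty$ for $U$ gives $B\ge0$. So $V(\Pi V^2-A)=0$. Analyticity at $1$ forces $V=0$, and likewise $U=0$.

Let $\gamma>0$. On the gap $\mathsf Q\ge0$, so $A\le0$. If $A=0$, then $U,V$ are bounded there while $\mathsf C$ is not. Hence $A<0$, so $U\to-\infty$ at $1$ and $V\to+\infty$ at $-1$. Thus $2U+V$ and $U+2V$ vanish at some points $\xi_-$ and $\xi_+$ of the gap.

The identity $4\mathsf Q^3-27\mathsf C^2=(U-V)^2(2U+V)^2(U+2V)^2$ gives
$$|B-\gamma\xi|\le g_A(\xi):=2|\Pi|\big((p^2+A/\Pi)/3\big)^{3/2},$$
with equality at $\xi_\pm$. Since $\mathsf C(\xi_-)<0<\mathsf C(\xi_+)$, we get
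$$B=\min(\gamma\xi+g_A)=\max(\gamma\xi-g_A).$$
As $g_A$ is even, $B=0$. As $g_A$ is strictly monotone in $A$ and the minimum is attained, $A$ is unique. Finally, $U$ and $V$ are the extreme roots of the cubic near $1$ and $-1$ respectively, so they are determined. ∎

The solution lives on a surface of genus zero. For $|d|<k$, set
$$\xi(w)=\frac{w\,(3-h-(1+h)w^2)}{2(1-hw^2)},\qquad r(w)=-\frac{k-d}{w-1}-\frac{k+d}{w+1}.$$
A point of the gap has three preimages $w_3<-1<w_2<1<w_1$. Put $r_j=r(w_j)$.

The critical values of $\xi(w)$ are real and lie outside the gap. The branches $w_1$ and $w_3$ continue off $[1,\infty)$ and $(-\infty,-1]$ respectively, and they exchange the half-planes. The function $r(w)$ preserves the half-planes. Hence $(r_1,r_3)\in\mathcal N$.

Symmetric functions of the $r_j$ are rational in ξ. Their behavior at $\pm1$ and $\infty$ shows that $r_1+r_2+r_3=0$ and that $(r_1,r_3)$ solves (3.1), with
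$$\text{(I)}\quad A_0=-k^2\frac{3+h}{1-h},\ \ B_0=0;\qquad\qquad\text{(II)}\quad A_0=-3(k-d)^2,\ \ B_0=6k^2d-2d^3 .$$

In the unit disc, $r_1-r_3$ has negative real part. The functions $r_1-r_2=2r_1+r_3$ and $r_3-r_2=r_1+2r_3$ each have exactly one zero there, which is real and simple. Call these zeros $\xi_-$ and $\xi_+$.

Solving the cubic for ξ gives, with $c=r^3-p^2r$,
$$\xi=\frac{\gamma+\kappa r}{2c}\pm S_0,\qquad S_0=-\frac{(r-\eta_+)(r-\eta_-)Y}{c},\qquad Y=\sqrt{r^2+2dr+k^2}.\tag{3.2}$$
In case (I), $\eta_\pm=\pm\eta$ with $\eta^2=2k^2(1+h)/(1-h)^2$. In case (II), $\eta_-<0<\eta_+$ are the roots of $r^2-dr-2k^2$. Two branches cross at each $\xi_\pm$, so $r_3(\xi_+)=\eta_+$ and $r_1(\xi_-)=\eta_-$.

## 4. Asymptotic analysis of the loop equations

We write $\mathbb E$ for $\mathbb E_s$. Throughout, $\mathbb D$ is a fixed closed disc centered at $0$, of radius less than $1$.

### 4.1 An a priori bound

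**Lemma 4.1.** *Consider any gas with $|T_0|+|T_1|\lesssim k^2$ and $|W_0|+|W_1|\lesssim k^3$, where $k\ge1$. Let $M=1+V(0)-U(0)$. Then $M/k$, $|\mathsf A'|_{\mathbb D}/k$ and $|\mathsf B'|_{\mathbb D}/k^2$ have bounded moments of every order.*

*Proof.* By (2.5), $\mathsf A'$ and $\mathsf B'$ are divergences of fields of size $O(1)$ and $O(M)$. Here we use $|V(x_i)|,|U(y_j)|\le M$. For a bounded field, $|\nabla|$ applied to $U$, $V$ or their derivatives is $O(M)$. So $|\nabla|\mathsf A'\lesssim M^2$ and $|\nabla|\mathsf B'\lesssim M^4$. By (2.4) and Cauchy's formula,
$$\big\||\mathsf A'|_{\mathbb D}\big\|_{2l}\lesssim\|M\|_{2l},\qquad \big\||\mathsf B'|_{\mathbb D}\big\|_{2l}\lesssim\|M^2\|_{2l}.$$

Every configuration also satisfies
$$M\lesssim k+|\mathsf A'|_{\mathbb D}^{1/2}+|\mathsf B'|_{\mathbb D}^{1/3}.$$
Otherwise a subsequence of $(U,V)/M$ would converge to a nonzero solution of (3.1) with $p=\kappa=\gamma=0$, contrary to Lemma 3.1. Thus $\|M\|_{6l}\lesssim k+\|M\|_{6l}^{2/3}$. The norm is finite, so it is $O(k)$. ∎

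### 4.2 Concentration

For the rest of this section, $k\to\infty$ in case (II), or in case (I) with $h\le h_1<1$. We take $\mathbb D$ to contain $\xi_\pm$ in its interior. Let
$$X=(X_1,X_2,X_3)=(U-r_1,\ -U-V-r_2,\ V-r_3).$$
The linearization of $(\Pi\mathsf Q,\Pi\mathsf C)$ is $\mathcal LX=\big(\Pi\sum r_jX_j,\ -\Pi\sum r_j^2X_j\big)$.

**Lemma 4.2.** *For $R_1,R_2$ analytic on $\mathbb D$, there are unique constants $A,B$ and a unique analytic $X$ with $\sum X_j=0$ such that $\mathcal LX=(R_1+A,R_2+B)$. Moreover,*
$$k|X|_{\mathbb D}+|A|+|B|/k\lesssim|R_1|_{\mathbb D}+|R_2|_{\mathbb D}/k .$$

*Proof.* The system is equivalent to
$$\Pi\prod_{l\ne j}(r_j-r_l)\,X_j=r_j(R_1+A)-(R_2+B),\qquad j=1,3 .$$
The right side must vanish at $\xi_-$ for $j=1$ and at $\xi_+$ for $j=3$. Since $\eta_+-\eta_-\asymp k$, these conditions determine $A$ and $B$. The maximum principle then bounds $X$. ∎

**Proposition 4.3.** *All moments of $|X|_{\mathbb D}$ are bounded.*

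*Proof.* By Lemma 4.1, the event $\{|\mathsf A'|_{\mathbb D}\le k^{3/2},\ |\mathsf B'|_{\mathbb D}\le k^{5/2}\}$ fails with probability $O(k^{-l})$ for every $l$. On this event $M\lesssim k$. Since $\kappa/k^2\to0$, compactness and Lemma 3.1 give $|X|_{\mathbb D}=o(k)$ there. Lemma 4.2, applied to (2.3), gives
$$|X|_{\mathbb D}\lesssim1+|X|_{\mathbb D}^2/k+|\mathsf A'|_{\mathbb D}/k+|\mathsf B'|_{\mathbb D}/k^2,$$
and the quadratic term can be absorbed. Off the event, use $|X|_{\mathbb D}\lesssim M+k$. ∎

### 4.3 Expansion of the moments

Replace $\mathsf A$ and $\mathsf B-W_1$ in (2.3) by constants $A$ and $B$, and count $p,d,r_j$ as being of order $k$. Lemma 4.2 produces a unique formal solution
$$X=X^{(1)}+X^{(2)}+\cdots,\qquad A=A_0+A_1+\cdots,\qquad B=B_0+B_1+\cdots .$$
Its terms have orders $k^{1-j}$, $k^{2-j}$ and $k^{3-j}$, and they are polynomials in $b$ and ε.

Let $G_{jl}(\xi,\xi')=\operatorname{Cov}(X_j(\xi),X_l(\xi'))$. Taking expectations in (2.3) gives first $\mathbb EX=X^{(1)}+O(1/k)$, and then
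$$\mathbb E\mathsf A=A_0+A_1+A_2+A_*+O(1/k),\qquad \mathbb E\mathsf B-W_1=B_0+B_1+O(k).\tag{4.1}$$
Here $(A_*,B_*)$ is the response, in Lemma 4.2, to the covariance part of the quadratic terms. The quadratic part of $\mathsf C-\eta_+\mathsf Q$ at $\xi_+$ is $3\eta_+X_2X_3$, and similarly at $\xi_-$. Therefore
$$B_*-\eta_+A_*=3\eta_+\Pi\,G_{23}(\xi_+,\xi_+),\qquad B_*-\eta_-A_*=3\eta_-\Pi\,G_{12}(\xi_-,\xi_-).\tag{4.2}$$

**The covariance.** Put $\phi(x)=\Pi(x)(x-\xi)^{-2}(x-\xi')^{-2}$, and let Res denote the sum of the residues at ξ and ξ′. By (2.4) and (2.5),
$$\mathbb E[\mathsf A'(\xi)U(\xi')]=\theta\,\mathbb E\!\int\!\phi\,d\mu_1,\qquad \mathbb E[\mathsf B'(\xi)U(\xi')]=\theta\,\mathbb E\!\int\!\phi V\,d\mu_1 .$$
Summing the residues of $\phi U$ and of $\phi t_1$ gives
$$\int\phi\,d\mu_1=-\operatorname{Res}\phi U,\qquad \int\phi V\,d\mu_1=\operatorname{Res}\phi\,(t_1-UV)+\delta(\phi,0).\tag{4.3}$$
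Likewise $\int\phi U\,d\mu_2=\operatorname{Res}\phi t_3+\delta(0,\phi)$. Take the covariance of the ξ-derivative of (2.3) with $U(\xi')$ and with $V(\xi')$. This gives
$$\partial_\xi\Big(\Pi\sum_jr_j^iG_{jl}\Big)=-\theta\operatorname{Res}\phi\,r_l^i+O(k^{i-1}),\qquad i=1,2,\quad l=1,3.\tag{4.4}$$

Now consider $\Gamma_{jl}=w_j'(\xi)w_l'(\xi')/(w_j(\xi)-w_l(\xi'))^2$. The function $\Pi\sum_jr_j^i\Gamma_{jl}$ is rational in ξ and bounded at infinity. Its only pole is at ξ′, where it has the polar part of $\Pi r_l^i/(\xi-\xi')^2$. Hence $\theta(\Gamma_{jl}-\delta_{jl}(\xi-\xi')^{-2})$ solves (4.4) without error. Its sum over $j$ is zero, so by Lemma 4.2 it equals $G_{jl}+O(1/k)$.

Suppose $d=0$. At $\xi_+$ we have $w_{2,3}=(-k\pm Y)/r$. The tangent cone of the curve gives $r_2'r_3'=(\eta^2-p^2)/(3\Pi)$. So $\Gamma_{23}=r_2'r_3'\,k^2/(4Y^4)$. Introduce
$$t=\frac{\eta^2}{Y(\eta)^2}=\frac{2(1+h)}{3+h^2},\qquad \lambda=1-\frac{p^2}{\eta^2}=\frac{1-h}{1+h}.$$
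Then (4.2) and the symmetry $\xi\mapsto-\xi$ give
$$A_*=-\tfrac14\theta\lambda t(1-t)+O(1/k).\tag{4.5}$$

**Higher orders.** In case (II), the expectation of every polynomial in values and derivatives of $X$ has a complete expansion in powers of $k^{-1/2}$, locally uniformly in the points. To see this, use (2.3) and Lemma 4.2 to write one factor $X$ as a sum of three terms:

- the deterministic term $X^{(1)}$;
- $k^{-1}$ times a linear image of a polynomial in $X$;
- a linear image of $(\mathsf A'/k,\mathsf B'/k^2)$.

Remove the last term by (2.4) and (4.3), applying (2.4) again to $\delta(\phi,0)$ and $\delta(0,\phi)$. Each moment is then expressed through moments of lower degree and $k^{-1}$ times other moments. All coefficients have expansions in $1/k$ and $d/k=\rho k^{-1/2}/3$. Induction on the order of approximation, and then on the degree, proves the claim. By (2.3), $\mathbb E\mathsf A$ and $\mathbb E\mathsf B$ have complete expansions too.

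### 4.4 Evaluation of the coefficients

**Proposition 4.4.** *In case (I), and in case (II) with $\rho=0$,*
$$\mathbb E\mathsf A=A_0+b_+k+\Lambda(h)+O(1/k),$$
*where*
$$\Lambda=\epsilon b_-\big(1-\tfrac32\lambda t\big)(1-\sqrt t)+(1-t)\Big(2\epsilon^2-\frac{11\epsilon^2+\theta}4\lambda t\Big).$$
*In case (II),*
$$\mathbb E\mathsf B=-4k^3+6k^2d-2d^3+2(b_-+\sqrt6\,\epsilon)k^2-(2b+\epsilon)kd+O(k).$$

*Proof.* It remains to compute the formal solution. By polynomial dependence we may assume $\epsilon\ne0$. With $\hat r=-\epsilon\partial_\xi$, direct multiplication gives the Miura factorization
$$(\hat r-U-\epsilon/z)(\hat r+U+V+b/z)(\hat r-V)=\hat r^3+(b_-/z)\hat r^2-T\hat r+W .$$
Thus $\exp(-\epsilon^{-1}\int V)$ is annihilated by
$$\Pi\,c(\hat r)+(\xi-1)\ell(\hat r)-A\hat r+B+W_1,\qquad \ell(r)=b_-r^2-\kappa r+W_1 ,$$
and $(\xi-1)^{-1}\exp(\epsilon^{-1}\int U)$ is annihilated by its transpose.

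Apply the Laplace transform, which sends $\hat r\mapsto r$ and $\xi\mapsto\epsilon\partial_r$. The operator and its transpose become second-order operators with the same normal form $\epsilon^2\partial_r^2-\mathcal Q$, where
$$\mathcal Q=1+\frac{\ell^2}{4c^2}-\frac\epsilon2\Big(\frac\ell c\Big)'+\frac{\ell+Ar-B-W_1}{c}.$$
Since $\ell+\epsilon c'=b_+(r^2-p^2)-\kappa r-\gamma$, we have $\mathcal Q=S_0^2+\mathcal Q_1+\mathcal Q_2+\cdots$, with
$$c\mathcal Q_1=-\frac{b_+(\gamma+\kappa r)}{2r}+b_-r^2+\frac{\epsilon\kappa}2+A_1r-B_1,\qquad \mathcal Q_2=\frac{b_+^2}{4r^2}-\frac{\epsilon^2c'^2}{4c^2}+\frac{(A_2-\epsilon b_-)r-B_2}{c}.$$

We have $r_3'(\xi_+)\ne0$ and $r_1'(\xi_-)\ne0$. Formal stationary phase in $1/k$ therefore carries the two WKB solutions to WKB solutions with coefficients analytic at $\eta_+$ and $\eta_-$. On the gap, $r_1$ and $r_3$ decrease while $r_2$ increases. Also $S_0'(\eta_\pm)<0$, so both solutions belong to the upper sign in (3.2). Consequently the equation
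$$S^2\pm\epsilon S'=\mathcal Q\tag{4.6}$$
has a formal solution $S_0+S_1+\cdots$ analytic at $\eta_\pm$. At first order this says
$$c\mathcal Q_1(\eta_\pm)=-\epsilon(\eta_+-\eta_-)Y(\eta_\pm).$$

In case (II), reduce $c\mathcal Q_1$ modulo $r^2-dr-2k^2$. This gives
$$B_1=2b_-k^2-(2b+\epsilon)kd+\epsilon\big(\eta_+Y(\eta_-)-\eta_-Y(\eta_+)\big).$$
The last bracket is even in $d$ and equals $2\sqrt6\,k^2+O(d^2)$. With (4.1), this proves the formula for $\mathbb E\mathsf B$.

Now let $d=0$, so that $\gamma=2k\eta^2$. The first-order conditions give $A_1=b_+k$ and $B_1=b_-\eta^2+2\epsilon\eta Y(\eta)$. Near $\eta$, solving $2S_0S_1+\epsilon S_0'=\mathcal Q_1$ gives
$$S_1=-\frac{b_+k}{2rY}+\frac{\epsilon c'}{2c}-K,\qquad K=\frac{b_-}{2Y}+\epsilon\Big(\frac{rY-\eta Y(\eta)}{(r^2-\eta^2)Y}+\frac r{2Y^2}\Big).$$
The second-order condition is $S_1^2+\epsilon S_1'=\mathcal Q_2$ at η. The condition at $-\eta$ is the same with $(\epsilon,b_-,B_2)$ negated and $b_+$ fixed. Averaging the two gives
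$$A_2=\epsilon b_++(\eta^2-p^2)\Big[K^2-\epsilon K'-\frac{\epsilon c'}cK-\frac{b_+^2}{4Y^2}\Big]_{r=\eta}.$$
At $r=\eta$ we have $\eta c'/c=1+2/\lambda$ and
$$\eta K=\tfrac12b_-\sqrt t+\epsilon(\tfrac12+t),\qquad \eta^2K'=-\tfrac12b_-t^{3/2}-\tfrac14\epsilon(1-2t+7t^2).$$
Substituting these values, with $b_+=b_-+3\epsilon$, yields
$$A_2=\epsilon b_-\big(1-\tfrac32\lambda t\big)(1-\sqrt t)+\epsilon^2(1-t)\big(2-\tfrac{11}4\lambda t\big).$$
Adding (4.5) gives Λ. ∎

## 5. Proofs of the theorems

### 5.1 Proof of Theorem 1.1

We return to the original units and consider a critical sequence. Fix $s>0$. By Lemma 4.1 with $k=1$, the pair $(U,V)$ is tight under $\mathbb P_s$, and $M$ has bounded moments.

**Step 1: counting functions of limit points.** Let $R=|z|$ be large, $H=|\operatorname{Im}z|\ge\frac12R^{3/5}$, and $M_z=|U(z)|+|V(z)|+R^{-1/3}$. Then $1/H\lesssim M_z$, and $\int|z-x|^{-1-l}d\mu_j\le M_zH^{-l}$ for $l\ge1$.

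By (2.5), $\mathsf A(z)-\mathsf A(s/2)$ is the divergence of a field bounded by a multiple of $R(1+|x|)/|z-x|\lesssim R^2/H$. For $\mathsf B$ there is an extra factor $M$. Hence (2.4) gives
$$\|\mathsf A(z)\|_{2l}\lesssim R^2H^{-1}\|M_z\|_{6l},\qquad \|\mathsf B(z)\|_{2l}\lesssim R^2H^{-1}\|M_z\|_{6l}^{3/2}.$$
The terms at $s/2$ contribute only $O(\sqrt{R/H})$, which is absorbed.

Next, $T-\mathsf Q=O(M_z/H)$, $W-\mathsf C=O(M_z^2/H)$, and $|U|+|V|\lesssim|\mathsf Q|^{1/2}+|\mathsf C|^{1/3}$. With (2.3), these estimates imply $\|M_z\|_{6l}\lesssim R^{-1/3}$ for large $n$. Every limit point therefore satisfies
$$\|\mathsf Q-\rho/z\|_l\lesssim R^{-1/3}/H,\qquad \|\mathsf C+1/z\|_l\lesssim R^{-1/2}/H .$$
By the mean value property and Borel–Cantelli, these bounds hold almost surely, uniformly for large $R$ and $H\ge R^{3/5}$, after multiplication by $R^{0.01}$.

So $U$ and $V$ lie within $O(R^{1/5}/H)$ of roots of $zr^3-\rho r-1$. These roots are at mutual distance of order $R^{-1/3}$. Continuity, and the signs of the real and imaginary parts on the imaginary axis, select
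$$U=-(-z)^{-1/3}+\tfrac\rho3(-z)^{-2/3}+O(R^{1/5}/H),\qquad V=z^{-1/3}+\tfrac\rho3z^{-2/3}+O(R^{1/5}/H).$$
In particular, $u=v=0$ in the limit.

Pleijel's inequality [Pl] states that $\mu_1[0,R]$ equals $(2\pi i)^{-1}\int U\,dz+O(H|U(R+iH)|)$, where the integral is over a counterclockwise arc from $R+iH$ to $R-iH$ avoiding $[0,\infty)$. Taking $H\asymp R^{3/5}$, and treating $\mu_2$ alike, we get
$$\mu_1[0,R]=\tfrac{\sqrt3}{2\pi}\big(\tfrac32R^{2/3}-\rho R^{1/3}\big)+o(R^{1/3}),\qquad \mu_2[-R,0]=\tfrac{\sqrt3}{2\pi}\big(\tfrac32R^{2/3}+\rho R^{1/3}\big)+o(R^{1/3}).\tag{5.1}$$

**Step 2: comparison.** We use the Holley–Preston inequality [Pr] in the following form. Suppose two gases have the same repulsive pair factors, and the ratios of their one-body weights are increasing. Then the first stochastically dominates the second. It applies because $\partial_x\partial_y\ln|x-y|>0$ and ordered configurations form a lattice.

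Condition on all but the first $N$ particles of each species. The conditional law depends on the outer particles through $x_{N+1}$, $y_{N+1}$ and their contributions to $U$ and $V$. This dependence is continuous when $x_{N+1}>s$ and $y_{N+1}<0$, so the description passes to limit points. There $u=v=0$, and the one-body weights are convergent products over the outer particles. The conditional law thus increases with their positions.

Take independent samples of two limit points with parameters $\rho<\rho'$. By (5.1), almost surely $x_i<x_i'$ and $y_i<y_i'$ for all large $i$. Letting $N\to\infty$ shows that the second law dominates the first.

**Step 3: uniqueness.** Let Φ be a bounded increasing smooth function, with bounded gradient, of finitely many values of $U$ and $V$ in the gap. Such functions determine the law.

Replacing $q$ by $q+\varepsilon/m$ shifts ρ by ε. By (2.6),
$$\theta q(p+q)\operatorname{Cov}\big(\theta^{-1}\textstyle\sum y_j,\Phi\big)=\operatorname{Cov}(vT_2-W_2,\Phi).$$
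The right side is bounded. Indeed, apply (2.5) at $z=s/2$ and then (2.4); the fields are $O(M(1+|x|))$, so $|\nabla|\Phi\lesssim M^2$. Since $mq(p+q)\to1$, it follows that $\partial_\varepsilon\mathbb E_s\Phi=O(1)$.

Step 2 now shows that any two limit points with the same ρ have expectations of Φ that differ by $O(\varepsilon)$, for every $\varepsilon>0$. So $\mathbb P_s$ converges, and the limit is the same for all critical sequences with the same limiting parameters.

**Step 4: removing the gap.** Choose $j\ge0$ with $a+j\theta\ge0$ and $\alpha+j\ge0$. Under $\mathbb P_0$, condition on $x_1,\dots,x_j$. Compare the remaining particles with the gas with parameters $(n-j,m,\alpha+j)$ and $s=1$, translated by $-1$. The ratios of the one-body weights are increasing, so our particles dominate that gas. By Lemma 4.1, $\sum_i(1+x_i)^{-1}$ is tight under $\mathbb P_0$.

With probability close to one, therefore, $x_{N+1}\ge2$ and $\sum_{i>N}1/x_i\le L$, for fixed $N$ and $L$. On this event, the conditional law of $x_1,\dots,x_N$ dominates the fixed law on $(0,1)^N$ with density proportional to $\prod x_i^ae^{-(1+4\theta L)x_i}|\Delta(x)|^{2\theta}$. Hence
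$$\lim_{s\to0}\liminf_{n\to\infty}\mathcal E(s)=1 .$$

The total variation distance between $\mathbb P_0$ and $\mathbb P_s$ is $1-\mathcal E(s)$, so $\mathbb P_0$ converges. By Lemmas 2.1 and 4.1, $\ln\mathcal E$ is locally Lipschitz in $s>0$, uniformly in $n$. Thus $\mathcal E(s)$ has a positive limit. Since θ may vary along a critical sequence, a diagonal argument gives continuity in β. ∎

### 5.2 Proof of Theorem 1.2

We begin with case (II), where $s=4k^{3/2}$. Lemma 2.1 and Proposition 4.4 give, for the limits of the finite-$n$ derivatives,
$$\theta s\,\partial_sF(s;0)=-3k^2+b_+k+\frac{\epsilon^2-\theta}{18}+O(1/k),$$
$$\theta\,\partial_\rho F=2k^{3/2}-\rho k-(b_-+\sqrt6\,\epsilon)k^{1/2}+\frac{\rho^3}{27}+\frac{(2b+\epsilon)\rho}6+O(k^{-1/2}).$$
Both remainders have complete expansions, by Section 4.3. Integrate first in $s$ and then in ρ, taking $n\to\infty$ after the integration. This proves (1.3) with some constant $C$. The errors are locally uniform in β and $F$ is continuous in β, so $C$ is continuous in β. It suffices to compute it for rational θ.

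Take the gas of case (I) with $p=q=(2\nu)^{-1/2}$, along those $n$ for which $m=\nu+\epsilon$ is an integer. This sequence is critical with $\rho=0$. For fixed $s$ we have $h\to0$ and $2\nu h\to k=(s/4)^{2/3}$. By Lemma 2.1,
$$\theta\ln\mathcal E=\Omega_n+\int_0^\sigma(A_0+b_+k)\frac{d\sigma}\sigma-\int_\sigma^\infty(\mathbb E\mathsf A-A_0-b_+k)\frac{d\sigma}\sigma,\tag{5.2}$$
where $\Omega_n$ does not depend on σ. The last integral converges by Lemma A.1. We evaluate the three terms in turn.

For the first term, let $\sigma\to\infty$ and use (2.2). Lerch's formula gives $\mathcal G(x)-\mathcal G(x+\theta)=\ln(\Gamma(1+x)/\sqrt{2\pi})$. So the logarithm of the product in (2.2) is
$$\mathcal G(0)-\mathcal G(\nu)-\mathcal G(\nu+b_+)+\mathcal G(2\nu+b_+).$$
Write $\mathcal P(\nu)$ for any fixed linear combination of $\nu^2\ln\nu$, $\nu^2$, $\nu\ln\nu$ and ν. The Mellin representation of the double zeta function gives, for fixed $x$,
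$$\theta\mathcal G(\nu+x)=\mathcal P(\nu)-\Big(\frac{x(x-\epsilon)}2+\frac{\epsilon^2-\theta}{12}\Big)\ln\nu+o(1).$$
The remaining factors in (2.2) contribute only to $\mathcal P$. So does the first integral in (5.2), because $A_0/\nu^2$ and $k/\nu$ depend only on σ. Hence
$$\Omega_n=\mathcal P(\nu)+\theta\mathcal G(0)+\frac{\epsilon^2-\theta}{12}\ln\frac\nu2-\frac{ab_+}2\ln2+o(1).$$

For the second term, note that
$$\frac{d\sigma}\sigma=\frac{3+h^2}{2h(1-h^2)}\,dh .$$
As $n\to\infty$ with $s$ fixed, the integral therefore tends to $-\frac94k^2+\frac32b_+k$.

In the third term we may replace the integrand by Λ, with total error $O(1/k)+o(1)$. Below the threshold $\sigma_0$ of Lemma A.1, this follows by integrating the error in Proposition 4.4. Above it, use Proposition 4.4 pointwise, Lemma A.1 and dominated convergence. Now
$$\Lambda\frac{d\sigma}\sigma=\frac{\epsilon b_-\,dt}{2t(1+\sqrt t)}+\frac{\epsilon^2(1-h)}{h(1+h)}\,dh-\frac{11\epsilon^2+\theta}{4}\Big(\frac1{3h}-\frac1{1+h}+\frac{2h}{3(3+h^2)}\Big)dh ,$$
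and $t$ runs from $2/3$ to $1$ as $h$ runs from $0$ to $1$. So, as $h\to0$,
$$\int_\sigma^\infty\Lambda\frac{d\sigma}\sigma=\epsilon b_-\ln\frac{2+\sqrt6}4-\epsilon^2\ln\frac23-\frac{\epsilon^2-\theta}{12}\ln(6h)+o(1).$$

Insert the three results in (5.2). The terms in $\ln\nu$ cancel. Since $\ln\mathcal E(s)$ converges by Theorem 1.1, $\mathcal P$ must vanish. We conclude that
$$\begin{aligned}\theta F(s;0)={}&-\frac94k^2+\frac32b_+k+\frac{\epsilon^2-\theta}{12}\ln\frac{3k}2+\theta\mathcal G(0)\\&-\frac{ab_+}2\ln2+\epsilon^2\ln\frac23-\epsilon b_-\ln\frac{2+\sqrt6}4+O(1/k).\end{aligned}$$
Substituting $k=(s/4)^{2/3}$ and $(2+\sqrt6)/4=2^{-3/2}(\sqrt2+\sqrt3)$ gives (1.4). ∎

## Appendix A. Widely separated species

**Lemma A.1.** *In case (I) there is $\sigma_0$ such that $|\mathbb E\mathsf A-A_0-b_+k|\lesssim\sigma^{-1/2}$ for all $\sigma\ge\sigma_0$, uniformly in $n$.*

*Proof.* Put $\hat x_i=p(x_i-s)/\nu$ and $\hat y_j=-py_j/\nu$. Let $f=(f_1,f_2)$, where
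$$f_1(t)=\frac1n\sum_ie^{-t\hat x_i},\qquad f_2(t)=\frac1m\sum_je^{-t\hat y_j}.$$
Both functions take values in $[0,1]$. Differentiating the partition function in these variables gives
$$\sigma^{-1}\mathbb E\mathsf A=-\nu^2+\nu\int_0^\infty e^{-\sigma t}\,\mathbb E\big[f_1(t)(mf_2(t)+a)\big]dt.\tag{A.1}$$

Let $\mathsf n_1,\mathsf n_2$ be the divergences of the fields $1-e^{-t\hat x}$ and $1-e^{-t\hat y}$, divided by $\nu^2$ and $\nu m$ respectively. We use $m=\nu+\epsilon$ and
$$\frac{e^{-tx'}-e^{-tx}}{x-x'}=\int_0^te^{-t'x-(t-t')x'}dt' .$$
This gives
$$f=1-\mathcal B(f,f)-\nu^{-1}\mathcal R(f)+\mathsf n,$$
where
$$\mathcal B_j(f,g)(t)=(f_j*g_j)(t)+\int_0^\infty e^{-\sigma t'}f_{3-j}(t')\big(g_j(t')-g_j(t+t')\big)dt',$$
$$\mathcal R_1=-\epsilon tf_1+\int_0^\infty e^{-\sigma t'}(\epsilon f_2(t')+a)\big(f_1(t')-f_1(t+t')\big)dt',\qquad \mathcal R_2=\epsilon f_2*f_2+\epsilon tf_2+b\int_0^tf_2 .$$
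For these fields $|\nabla|f_j(t')\le t$. So (2.4) gives $\mathbb E\mathsf n=0$ and $\|\mathsf n(t)\|_2\lesssim\sqrt{t(1+t)}/\nu$.

For $L\in\{4,8\}$, define the norm
$$[g]_L=\sup_{t,j}\ \|g_j(t)\|_2\,(t+1/\sigma)^{-1/2}e^{-Lt}.$$
If $f$ and $\tilde f$ take values in $[0,1]$, the map $g\mapsto\mathcal B(f,g)+\mathcal B(g,\tilde f)$ has norm at most $2/L+O(1/\sigma)$. This is at most $3/4$ for $\sigma\ge\sigma_0$.

Subtracting the equations for independent gases of two sizes gives $[f-\tilde f]_4\lesssim1/\nu+1/\tilde\nu$. Thus there is a deterministic $f^0$ with $f^0=1-\mathcal B(f^0,f^0)$ and $[f-f^0]_4\lesssim1/\nu$.

Now take expectations, and invert the linearization at $f^0$ by a Neumann series. The quadratic remainder is $O(\nu^{-2})$ in $[\cdot]_8$. Hence $\mathbb Ef=f^0+f^1/\nu+O(\nu^{-2})$ in that norm, with $f^1$ independent of $n$. Then (A.1) gives
$$\mathbb E\mathsf A=\nu^2g_0(\sigma)+\nu g_1(\sigma)+O(\sigma^{-1/2})$$
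for some functions $g_0,g_1$. Letting $n\to\infty$ at fixed σ and comparing with Proposition 4.4 identifies the first two terms as $A_0$ and $b_+k$. ∎
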